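\documentclass[10pt]{amsart}
\usepackage{amssymb,esint}

\newcommand{\bR}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\pa}{\partial}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\Div}{\operatorname{div}}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Regularizing Effect for Conservation Laws]{Regularizing Effect for Scalar Conservation Laws:\\ Arbitrary Space Dimension,\\ and a Single Entropy in Dimension One}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study bounded weak solutions of scalar conservation laws whose entropy production is a signed Radon measure. Golse and Perthame proved that, for a uniformly convex flux in space dimension one, they belong to $B^{1/3,3}_{\infty,loc}$. We remove the restrictions on dimension and convexity. If the flux $a$ satisfies the Lions--Perthame--Tadmor nondegeneracy condition with exponent $1/\beta$, and $a'\in C^r$, these solutions belong to $B^{1/p,p}_{\infty,loc}$ with $p=1+\beta+\max(1,\beta/r)$. The exponent is optimal for every smooth flux, and in dimension one it is optimal in each class $C^r$ with $r\le\beta$. We also show that, for a strictly convex flux in dimension one, the production of one uniformly convex entropy controls that of all the others. This answers a question of Golse and Perthame, and yields their theorem from a single entropy.
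\end{abstract}

\maketitle

\section{Introduction}

Consider a bounded weak solution $u\equiv u(t,x)$ of the scalar conservation law
\begin{equation}\label{CL}
\pa_tu+\Div_xa(u)=0\quad\hbox{ in }\Omega:=(0,T_*)\times\bR^d\,.
\end{equation}
After an affine change of unknown we may assume that $0\le u\le1$, and the flux $a$ belongs to $C^1([0,1];\bR^d)$. The production of an entropy $\eta\in C^1([0,1])$ is the distribution
$$
\mu_\eta:=\pa_t\eta(u)+\Div_xq_\eta(u)\,,\qquad q_\eta'=\eta'a'\,.
$$
Set $\chi(t,x,v):=\indc_{v<u(t,x)}$, and let $m:=\pa_t\min(u,v)+\Div_xa(\min(u,v))$ for $v\in[0,1]$, with $m:=0$ for other values of $v$. One then has the kinetic formulation \cite{LPT}
\begin{equation}\label{Kin}
(\pa_t+a'(v)\cdot\nabla_x)\chi=\pa_vm\,,\qquad\mu_\eta=-\int\eta''(v)\,m\,dv\quad\hbox{ for }\eta\in C^2\,.
\end{equation}
Entropy solutions are those for which $m\ge0$. We call $u$ a \emph{quasi-solution} if $m$ is a signed, locally finite Radon measure on $\Omega\times\bR$ (see \cite{DOW03}).

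If $a$ is affine, then $m=0$ for every solution, and there is no regularizing effect. The nonlinearity of the flux is usually measured by the condition
\begin{equation}\label{ND}
\big|\{v\in[0,1]\,:\,|\tau+\xi\cdot a'(v)|\le\eps\}\big|\le C_0\eps^{1/\beta}\quad\hbox{ for }\tau^2+|\xi|^2=1\,,\ \eps>0\,,
\end{equation}
where $\beta\ge1$. For instance, $\beta=d$ for the multidimensional Burgers equation, where $a'(v)=(v,v^2,\dots,v^d)$. For a smooth flux, the cheapest jumps of size $\delta$ carry a mass $|m|$ of order $\delta^{\beta+2}$ per unit area. The best regularity one can hope for is therefore $B^{1/p,p}_{\infty,loc}$ with $p=\beta+2$. This means that
$$
\int_K|u(z+h)-u(z)|^pdz\le C_K|h|\,,\qquad z=(t,x)\,,
$$
for each compact $K\subset\Omega$ and all small $h\in\bR^{d+1}$.

Golse and Perthame \cite{GP} reached this space when $d=1$ and $a$ is convex. Their main theorem is the case $a''>0$, $p=3$, which is optimal by the examples of De Lellis and Westdickenberg \cite{DW}. Their interaction identity is one-dimensional, and convexity is what gives it a sign. For general $C^2$ fluxes satisfying \eqref{ND}, Lions, Perthame and Tadmor \cite{LPT} obtained $s$ derivatives for all $s<1/(1+2\beta)$, with an integrability exponent below $2$. Tadmor and Tao \cite{TT} improved this to $s<1/(2+\beta)$ under a further assumption, which fails already for $a'(v)=v^2$ (see \cite{GL}). That order of differentiability was also obtained for polynomial model fluxes by Crippa, Otto and Westdickenberg \cite[Proposition 4.4]{COW}, and for power fluxes in dimension one by Gess and Lamy \cite{GL}. To our knowledge, the endpoint space with the right integrability has not been reached outside the convex one-dimensional case.

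For $r>0$ we write $k:=\lceil r\rceil-1$, and we denote by $C^r$ the functions whose $k$-th derivative is H\"older continuous of exponent $r-k\in(0,1]$. In particular, $r=1$ means Lipschitz continuous.

\begin{Thm}\label{T-Main}
Let $d\ge1$ and $r>0$. Assume that $a'\in C^r([0,1];\bR^d)$ satisfies \eqref{ND}. Then every quasi-solution of \eqref{CL} belongs to $B^{1/p,p}_{\infty,loc}(\Omega)$, with
\begin{equation}\label{Def-p}
p=1+\beta+\max(1,\beta/r)\,.
\end{equation}
\end{Thm}

Thus $p=\beta+2$ for smooth fluxes, and $p=d+2$ for the multidimensional Burgers equation. We show that this is optimal for every smooth flux. When $r<\beta$, the loss in \eqref{Def-p} is real, as we show by examples in dimension one. In particular, for $r=1$ the order $1/(1+2\beta)$ of \cite{LPT} is attained, and it cannot be improved for quasi-solutions. The same examples disprove, for fluxes of any finite smoothness, the conjecture of \cite{LPT} that entropy solutions have $s$ derivatives in $L^1$ for all $s<1/\beta$. That conjecture remains open for $C^\infty$ fluxes.

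Our second result weakens the entropy hypothesis in \cite{GP}. Let $d=1$, $a''>0$ and $\eta''>0$. If $\mu_\eta\le0$ for this one entropy, then $u$ is an entropy solution, by a theorem of Panov \cite{Panov}; see also De Lellis, Otto and Westdickenberg \cite{DOW04}. If $\mu_\eta$ is only a signed measure, then $u\in B^{1/4,4}_{\infty,loc}$ by \cite[Theorem 5.1]{GP}, and Lamy and Otto \cite{LO} bounded the dimension of the set of non-Lebesgue points for the Burgers equation. Golse and Perthame ask in \cite[Section 5]{GP} whether all entropy productions are then measures. The answer is yes.

\begin{Thm}\label{T-One}
Let $d=1$, and let $a\in C^1([0,1])$ be strictly convex. Let $u$ be a weak solution of \eqref{CL} such that $\mu_\eta$ is a signed Radon measure for one convex $\eta\in C^1([0,1])$. If $\theta\in C^1([0,1])$ is such that $\theta$ and $\eta-\theta$ are convex, then $\mu_\theta$ is a Radon measure, and
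$$
-\mu_\eta^-\le\mu_\theta\le\mu_\eta^+\,.
$$
In particular, if $a,\eta\in C^2$ with $a''>0$ and $\eta''>0$, then $u$ is a quasi-solution and belongs to $B^{1/3,3}_{\infty,loc}(\Omega)$.
\end{Thm}

Neither proof uses the Fourier transform. In Section \ref{S-Flow} we regard \eqref{Kin} as a continuity equation in $(z,v)$, and count the trajectories along which $v$ changes appreciably. In Section \ref{S-Transp} we deduce that narrow velocity averages are almost invariant in the direction of transport. Section \ref{S-Reg} combines several directions to prove Theorem \ref{T-Main}, and establishes its optimality. As in \cite{COW,GP}, it is essential that $\chi$ is monotone in $v$. Section \ref{S-One} proves Theorem \ref{T-One} by a different method, based on the Hamilton--Jacobi equation.

\section{The Kinetic Flow}\label{S-Flow}

In Sections \ref{S-Flow}--\ref{S-Reg} we set $n:=d+1$ and $b(v):=(1,a'(v))$, extended to a compactly supported $C^r$ function on $\bR$. Vectors are measured in the maximum norm. The constants $C,c>0$ depend only on $d$, $r$, $\beta$, $C_0$ and $\|b\|_{C^r}$. We consider functions $\rho$ such that
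\begin{equation}\label{Rho}
0\le\rho\le1\,,\qquad\pa_v\rho\le0\,,\qquad b(v)\cdot\nabla_z\rho=\pa_v\mathfrak m\quad\hbox{ in }\bR^n\times\bR\,.
\end{equation}

Assume in this section that $b$, $\rho$ and $\mathfrak m$ are smooth, that $\inf\rho>0$, and that $\mathfrak m$ grows at most linearly in $v$, uniformly in $z$. The vector field $(b,-\mathfrak m/\rho)$ has a global flow $\Phi_s=(Z_s,V_s)$, and by \eqref{Rho} this flow preserves the measure $\rho\,dzdv$. This is a smooth version of the Lagrangian representation of \cite{BBM,MarStr,AMT}. Set
$$
f:=\rho^{-1}|\mathfrak m|\,\indc_{-1\le v\le2}\,,\qquad E(T,\lambda):=\Big\{(z,v)\,:\,\int_{-T}^Tf(\Phi_s(z,v))\,ds\ge\lambda\Big\}\,.
$$
Since $|\dot V_s|=f\circ\Phi_s$ as long as $V_s\in[-1,2]$, one has
\begin{equation}\label{Good}
(z,v)\notin E(T,\lambda)\,,\ \ v\in[-\tfrac12,\tfrac32]\,,\ \ \lambda\le\tfrac12\quad\Longrightarrow\quad\sup_{|s|\le T}|V_s-v|<\lambda\,.
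\end{equation}

Chebyshev's inequality bounds the measure of each set $E(T,\lambda)$. To reach the endpoint in Theorem \ref{T-Main}, we need to sum these bounds over scales at no cost. The next lemma does so. It is a discrete relative of the weak type inequalities for $BV$ functions in \cite{BSVY}.

\begin{Lem}\label{L-Sum}
If $0<T_i\le T_{i+1}$ and $0<\lambda_{i+1}\le\lambda_i/2$ for all $i\ge0$, then
$$
\sum_i\frac{\lambda_i}{T_i}\iint_{E(T_i,\lambda_i)}\rho\,dzdv\le8\iint_{-1\le v\le2}|\mathfrak m|\,dzdv\,.
$$
\end{Lem}

\begin{proof}
It suffices to treat finitely many indices $i\le i_*$. Let $\nu$ be a finite positive measure on $\bR$, and let $F_i:=\{s:\nu([s-T_i,s+T_i])\ge\lambda_i\}$. For $i=0,1,\dots$ in turn, choose a maximal family of intervals $[s-T_i,s+T_i]$ with $s\in F_i$ that are disjoint from each other and from those already chosen. Let $N_i$ be their number. Then $\sum N_i\lambda_i\le\nu(\bR)$. Each point of $F_i$ lies within $2T_i$ of the center of an interval chosen at some step $j\le i$. Hence
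$$
\sum_i\frac{\lambda_i}{T_i}|F_i|\le4\sum_i\lambda_i\sum_{j\le i}N_j\le8\sum_jN_j\lambda_j\le8\nu(\bR)\,.
$$
Apply this to $\nu=f(\Phi_s(z,v))\indc_{|s|\le L+T_{i_*}}ds$. The set $F_i$ then contains all $s\in[-L,L]$ such that $\Phi_s(z,v)\in E(T_i,\lambda_i)$. Integrating against the invariant measure gives
$$
2L\sum_i\frac{\lambda_i}{T_i}\iint_{E(T_i,\lambda_i)}\rho\le16(L+T_{i_*})\iint f\rho\,,
$$
and we let $L\to\infty$.
\end{proof}

\section{Transport along a Single Velocity}\label{S-Transp}

For a function $g$ on $\bR^n$, let $D_hg:=g(\cdot+h)-g$, let $\langle g\rangle_R(z)$ be the mean of $g$ over the cube $z+[-R,R]^n$, and set
$$
[g]_\eps:=\int_{\bR^n}(g-\eps)_+\,dz\,.
$$
This quantity is convex and translation invariant, and $[g+g']_{\eps+\eps'}\le[g]_\eps+[g']_{\eps'}$. We use these properties without further mention.

Let $\rho$ satisfy \eqref{Rho}, where now $\rho$ and the Radon measure $\mathfrak m$ are compactly supported in $z$. Set $M:=|\mathfrak m|(\bR^n\times[-2,3])$. Given $R,T,\lambda,\eps>0$, define
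\begin{equation}\label{Def-B}
W(z,v):=\fint_v^{v+\lambda}\langle\rho(\cdot,v')\rangle_R(z)\,dv'\,,\qquad
\cB(v):=\sup_{|s|\le T}\big[\,|D_{sb(v)}W(\cdot,v)|\,\big]_\eps\,.
\end{equation}
The function $W$ is nonincreasing in $v$. The following estimate does not use \eqref{ND}.

\begin{Prop}\label{P-Transp}
There exist $c_0,C>0$ with the following property. Let $R>0$ and $0<\eps\le1$. Let $T_i$ and $\lambda_i$ be as in Lemma \ref{L-Sum}, with
$$
\lambda_i\le\tfrac14\,,\qquad T_i\lambda_i^r\le c_0\,\eps^{k+1}R\,.
$$
Let $\cB_i$ be defined by \eqref{Def-B} with $T=T_i$ and $\lambda=\lambda_i$. Then
$$
\sum_i\frac{\lambda_i}{T_i}\int_0^1\cB_i(v)\,dv\le C\eps^{-3k-3}M\,.
$$
\end{Prop}

The flow only controls suitably mollified functions. The following lemma, which we shall use twice, removes the mollification.

\begin{Lem}\label{L-Tel}
Let $g\in L^\infty(\bR^n)$, and let $\Lambda:\bR^l\to\bR^n$ be linear. Assume that $g_\ell:=\fint_{|y|\le\ell}g(\cdot+\Lambda y)\,dy$ converges to $g$ a.e.\ as $\ell\to0$. Let $\ell_j=2^{-j}\ell_0$, let $\eps_j>0$, and set
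$$
A_j:=\sup_{|y|\le\ell_j}\big[\,|D_{\Lambda y}g_{\ell_j}|\,\big]_{\eps_j}\,.
$$
Then $\big[\,|D_{\Lambda y}g|\,\big]_{2\sum\eps_j}\le2\sum_{j\ge0}A_j$ for all $|y|\le\ell_0$.
\end{Lem}

\begin{proof}
Cutting a cube into $2^l$ equal cubes shows that $g_{\ell_{j-1}}$ is a mean of translates of $g_{\ell_j}$ by vectors $\Lambda y$ with $|y|=\ell_j$. Hence $[\,|g_{\ell_{j-1}}-g_{\ell_j}|\,]_{\eps_j}\le A_j$. Summing over $j\ge1$ bounds $g-g_{\ell_0}$. It remains to write $D_{\Lambda y}g=D_{\Lambda y}g_{\ell_0}+D_{\Lambda y}(g-g_{\ell_0})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P-Transp}]
After rescaling $\eps$, it suffices to treat $\eps\le1/(2k+2)$, with the threshold $\eps$ in \eqref{Def-B} replaced by $C\eps$.

\smallskip
\emph{Step 1: regularization.} Mollify $\rho$ and $\mathfrak m$ at scale $\eps'$ in $z$ and $\eps''$ in $v$, and mollify $b$ at scale $\eps''$. The mollified functions satisfy the equation in \eqref{Rho} up to an error that is supported in a fixed compact set of $z$ and bounded by $C(\eps'')^{\min(r,1)}/\eps'$. Choose $\eps''$ so that this bound tends to $0$ with $\eps'$, and add to $\mathfrak m$ the primitive in $v$ of the error that vanishes at $v=0$. Finally, replace $(\rho,\mathfrak m)$ by $(\rho+\eps',\mathfrak m)/(1+\eps')$.

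We are now in the setting of Section \ref{S-Flow}, with the same bound on $\|b\|_{C^r}$ and with $\iint_{-1\le v\le2}|\mathfrak m|\le M+o(1)$. As $\eps'\to0$, the functions $W$ converge pointwise and are uniformly Lipschitz in $z$. By Fatou's lemma, it is enough to prove the estimate in this smooth setting.

\smallskip
\emph{Step 2: one displacement.} Fix $v_0\in[0,1]$ and $\lambda\le\frac14$. Let $J^*:=[v_0-\lambda,v_0+2\lambda]$ and
$$
\gamma(v):=(1,\omega,\dots,\omega^k)\in\bR^{k+1}\,,\qquad\omega=(v-v_0)/\lambda\,.
$$
By Taylor's formula, there is a linear map $\Lambda:\bR^{k+1}\to\bR^n$ such that
$$
b(v_0)=\Lambda\gamma(v_0)\,,\qquad|b(v)-\Lambda\gamma(v)|\le C\lambda^r\quad\hbox{ on }J^*\,.
$$
Let $\ell>0$ satisfy $\ell\lambda^r\le c_0\eps^{k+1}R$, and set
$$
G(z,v):=\fint_{|y|\le\ell}\langle\rho(\cdot,v)\rangle_R(z+\Lambda y)\,dy=\frac1{\|\phi\|_{L^1}}\int\phi(z'-z)\rho(z',v)\,dz'\,,
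$$
where $\phi(z):=|\{y:|y|\le\ell,\ |z-\Lambda y|\le R\}|$. Define $\phi^+$ like $\phi$, with $\ell$ and $R$ multiplied by $1+\eps$. Then $\|\phi^+\|_{L^1}=(1+\eps)^{k+1+n}\|\phi\|_{L^1}$, and
\begin{equation}\label{Kernel}
\phi(z)\le\phi^+(z+\Lambda y_0+z_0)\quad\hbox{ whenever }|y_0|\le\eps\ell\,,\ |z_0|\le\eps R\,.
\end{equation}
In particular, $0\le\phi^+-\phi$ and $\|\phi^+-\phi\|_{L^1}\le C\eps\|\phi\|_{L^1}$. Next, set
$$
S:=C_1\eps^{-k}\ell\,,\qquad\sigma:=c_1\eps^{k+1}\lambda\,,\qquad e:=\iint_{E(S,\eps\sigma)\cap\{v\in J^*\}}\rho\,.
$$
The constant $C_1$ is fixed in Step 3. Then $c_1\le\frac12$ and $c_0$ are chosen small in terms of $C_1$. We claim that, for $v\in[v_0-\lambda/2,v_0+\lambda]$ and $|s|\le S$,
\begin{equation}\label{OneStep}
\big[G(\cdot,v)-G(\cdot+s\Lambda\gamma(v),v-2\sigma)\big]_{C\eps}\le e/\sigma\,.
\end{equation}

Indeed, consider the trajectory issued from $(z',v')\notin E(S,\eps\sigma)$, with $v'\in[v-\sigma,v]$. By \eqref{Good}, for times in $[-S,S]$ its velocity variable stays in the interval $J':=[v-\sigma-\eps\sigma,v+\eps\sigma]\subset J^*$. Integrating $\dot Z=b(V)$ gives
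$$
Z_s=z'+s\Lambda\gamma(v)+\Lambda y_0+z_0\,,\qquad|y_0|\le CS\sigma/\lambda\le\eps\ell\,,\quad|z_0|\le CS\lambda^r\le\eps R\,.
$$
By \eqref{Kernel}, $\phi(z'-z)\le\phi^+(Z_s-z-s\Lambda\gamma(v))$ for every $z$. Since the flow preserves $\rho\,dzdv$ and $0\le\rho\le1$, it follows that
$$
\int_{v-\sigma}^vG(z,v')\,dv'\le\int_{J'}\big(G(z+s\Lambda\gamma(v),v')+C\eps\big)\,dv'+\mathcal E(z)\,.
$$
Here $\mathcal E\ge0$ is the contribution of the points of $E(S,\eps\sigma)$ to the left hand side, so that $\int\mathcal E\,dz\le e$. As $G$ is nonincreasing in $v$ and $|J'|=(1+2\eps)\sigma$, this proves \eqref{OneStep}.

\smallskip
\emph{Step 3: $k+1$ displacements.} For $v\in[v_0,v_0+\lambda]$, let $v^i:=v-i\eps\lambda$. By Lagrange interpolation, each $y$ with $|y|\le\ell$ can be written as
$$
y=\sum_{i=0}^ks_i\gamma(v^i)\,,\qquad|s_i|\le C_1\eps^{-k}\ell\,,
$$
with $C_1$ depending only on $k$. Apply \eqref{OneStep} successively at $v^0,\dots,v^k$. Since $v^{i+1}\le v^i-2\sigma$, monotonicity gives
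$$
\big[G(\cdot,v)-G(\cdot+\Lambda y,v-(k+1)\eps\lambda)\big]_{C\eps}\le(k+1)e/\sigma\,.
$$
Average over $v\in[v_0,v_0+\lambda]$. The shift in $v$ changes the average of $G$ by at most $(k+1)\eps$. With $g:=W(\cdot,v_0)$ and the notation of Lemma \ref{L-Tel}, using both $y$ and $-y$, we obtain
\begin{equation}\label{Chain}
\sup_{|y|\le\ell}\big[\,|D_{\Lambda y}g_\ell|\,\big]_{C\eps}\le C\eps^{-k-1}\lambda^{-1}e\,.
\end{equation}

\smallskip
\emph{Step 4: summation.} Take $\lambda=\lambda_i$, and use \eqref{Chain} with $\ell_j=2^{-j}T_i$ and $\eps_j=2^{-j/(6k+6)}\eps$ in place of $\ell$ and $\eps$. The condition $\ell_j\lambda_i^r\le c_0\eps_j^{k+1}R$ holds for all $j\ge0$. Since $sb(v_0)=\Lambda(s\gamma(v_0))$ and $|\gamma(v_0)|=1$, Lemma \ref{L-Tel} yields
$$
\cB_i(v_0)\le\frac C{\lambda_i}\sum_j\eps_j^{-k-1}\iint_{E_{ij}\cap\{|v-v_0|\le2\lambda_i\}}\rho\,,\qquad
E_{ij}:=E\big(C_1\eps_j^{-k}2^{-j}T_i,\,c_1\eps_j^{k+2}\lambda_i\big)\,.
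$$
Integrate in $v_0$, and apply Lemma \ref{L-Sum} for each fixed $j$:
$$
\sum_i\frac{\lambda_i}{T_i}\int_0^1\cB_i\le C\sum_j\eps_j^{-k-1}\sum_i\frac{\lambda_i}{T_i}\iint_{E_{ij}}\rho\le CM\sum_j2^{-j}\eps_j^{-3k-3}\,.
$$
The last sum equals $\eps^{-3k-3}\sum_j2^{-j/2}$, which completes the proof.
\end{proof}

\section{Optimal Regularity in Any Space Dimension}\label{S-Reg}

Theorem \ref{T-Main} is a consequence of the following estimate.

\begin{Thm}\label{T-Quant}
Under the assumptions of Theorem \ref{T-Main}, let $\varphi\in C^\infty_c(\Omega)$ with $0\le\varphi\le1$. Then, for all $h\in\bR^n$,
$$
\int_{\{\varphi(z)=\varphi(z+h)=1\}}|u(z+h)-u(z)|^pdz\le C|h|\Big(\int\varphi\,d|m|+\|\nabla\varphi\|_{L^1}\Big)\,.
$$
\end{Thm}

Since $u$ is bounded, it follows that $u\in B^{1/\max(p,q),q}_{\infty,loc}(\Omega)$ for every $q\in[1,\infty)$.

The exponent $p$ arises as follows. With velocities taken from an interval of length $\delta$, a displacement $h$ takes a time $T\sim|h|\delta^{-\beta}$. Proposition \ref{P-Transp} tolerates changes of velocity of size $\lambda$, provided that $T\lambda^r\lesssim|h|$. We also need $\lambda\lesssim\delta$. This leads to $\lambda\sim\delta^\kappa$, where
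$$
\kappa:=\max(1,\beta/r)\,,\qquad p=1+\beta+\kappa\,.
$$

\begin{proof}
The function $\rho:=\varphi\chi$ satisfies \eqref{Rho} with $\mathfrak m:=\varphi m+\int_0^v\chi\,b\cdot\nabla\varphi\,dv'$. Thus $M\le\int\varphi\,d|m|+C\|\nabla\varphi\|_{L^1}$.

We use \eqref{ND} only in the following way. If $\Gamma\subset[0,1]$ has positive measure, then $\sup_\Gamma|\zeta\cdot b|\ge c|\Gamma|^\beta$ for each unit vector $\zeta$. The convex hull of $\pm b(\Gamma)$ therefore contains a ball of radius $c|\Gamma|^\beta$ centered at $0$. By Carath\'eodory's theorem, each $h\in\bR^n$ can be written as
\begin{equation}\label{Span}
h=\sum_{l=0}^ns_lb(v_l)\,,\qquad v_l\in\Gamma\,,\quad v_0\ge\dots\ge v_n\,,\quad|s_l|\le C|h||\Gamma|^{-\beta}\,.
\end{equation}

Fix $R>0$ and $0<\eps\le\frac14$. For $i\ge0$, set
$$
\delta_i:=2^{-i}\,,\qquad T_i:=C_2R(\eps\delta_i)^{-\beta}\,,\qquad\lambda_i:=c_2\eps^{N_0}\delta_i^\kappa\,,
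$$
where $N_0:=\max(1,(\beta+k+1)/r)$. Here $C_2$ is large, and then $c_2\le1$ is small. Since $\kappa\ge1$ and $\kappa r\ge\beta$, the assumptions of Proposition \ref{P-Transp} hold, and $\lambda_i\le\eps\delta_i$.

Let $\cD_i$ be the set of dyadic subintervals of $[0,1]$ of length $\delta_i$. For $I\in\cD_i$, let $\rho_I:=\fint_I\rho\,dv$. Consider an interval $I'=[v',v'+\eps\delta_i]\subset I$. The set
$$
\Gamma:=\Big\{v\in I'\,:\,\cB_i(v)\le2\fint_{I'}\cB_i\Big\}
$$
has measure at least $\eps\delta_i/2$. Hence each $h$ with $|h|\le R$ has a decomposition \eqref{Span} with $|s_l|\le T_i$. Perform the displacements $s_lb(v_l)$ in the order $l=0,\dots,n$. Since $W$ is nonincreasing in $v$, we get
$$
\big[W(\cdot,v'+\eps\delta_i)-W(\cdot+h,v')\big]_{(n+1)\eps}\le2(n+1)\fint_{I'}\cB_i\,.
$$
Now average over all admissible $v'$. The averages of $W(\cdot,v'+\eps\delta_i)$ and of $W(\cdot,v')$ both differ from $\langle\rho_I\rangle_R$ by at most $C\eps$. Using $h$ and $-h$, we find
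$$
\sup_{|h|\le R}\big[\,|D_h\langle\rho_I\rangle_R|\,\big]_{C\eps}\le\frac C{\delta_i}\int_I\cB_i\,.
$$
Moreover, $\delta_i^{p-1}=\delta_i^{\beta+\kappa}=C\eps^{-N_0-\beta}R\lambda_i/T_i$. Proposition \ref{P-Transp} therefore gives, with $N:=N_0+\beta+3k+3$,
\begin{equation}\label{Moll}
\sum_i\sum_{I\in\cD_i}\delta_i^p\sup_{|h|\le R}\big[\,|D_h\langle\rho_I\rangle_R|\,\big]_{C\eps}\le C\eps^{-N}RM\,.
\end{equation}

Given $h\ne0$, use \eqref{Moll} with $R_j=2^{-j}|h|$ and $\eps_j=2^{-j/(2N)}\eps$, and apply Lemma \ref{L-Tel} to each $\rho_I$, with $\Lambda$ the identity of $\bR^n$. Fix $\eps$ so small that the resulting threshold is at most $\frac12$. Then
$$
\sum_i\sum_{I\in\cD_i}\delta_i^p\big[\,|D_h\rho_I|\,\big]_{1/2}\le CM\sum_j\eps_j^{-N}R_j\le CM|h|\,.
$$
Finally, suppose that $\varphi(z)=\varphi(z+h)=1$ and $2\delta_i\le|D_hu(z)|<4\delta_i$. Some $I\in\cD_i$ lies between $u(z)$ and $u(z+h)$, and for this interval $|D_h\rho_I(z)|=1$. Thus
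$$
|D_hu(z)|^p\le2\cdot4^p\sum_i\sum_{I\in\cD_i}\delta_i^p\big(|D_h\rho_I(z)|-\tfrac12\big)_+\,,
$$
and we conclude by integrating in $z$.
\end{proof}

We turn to optimality. For a $C^\infty$ flux satisfying \eqref{ND}, the least admissible $\beta$ is an integer. It equals the largest order of vanishing on $[0,1]$ of the functions $\tau+\xi\cdot a'$ with $(\tau,\xi)\ne0$; see \cite{Junca}.

\begin{Thm}\label{T-Opt}
Let $T_*=1$, and consider the following two situations.

\noindent{\rm(a)} The dimension $d$ is arbitrary, $a$ is any $C^\infty$ flux satisfying \eqref{ND}, $\beta$ is the least admissible exponent, and $p=\beta+2$.

\noindent{\rm(b)} One has $d=1$, $\beta\ge1$, $0<r\le\beta$ and $p=1+\beta+\beta/r$, and $a$ is a suitable flux satisfying \eqref{ND} with $a'\in C^r$.

In both cases, there is a quasi-solution that does not belong to $B^{s,q}_{\infty,loc}(\Omega)$ for any $q\in[1,\infty)$ and any $s>1/\max(p,q)$.

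In case {\rm(b)}, there is also an entropy solution such that $u(t,\cdot)\notin W^{s,1}_{loc}(\bR)$ for all $t\in(0,1)$ and all $s<1$ with $s>1/(\beta+\beta/r-1)$.
\end{Thm}

If $r<\beta$, the last threshold is smaller than $1/\beta$. Since $r$ is arbitrary, the Lions--Perthame--Tadmor conjecture, as stated for instance in \cite{CJ}, fails for fluxes of class $C^N$, however large $N$ is. For the status of the $C^\infty$ case, see \cite{GGJJ}.

The solutions below are built from many small jumps, as in \cite{DW}. The new ingredient is the flux in (b), which stays much closer to affine functions than \eqref{ND} suggests. The relevance of this distance for entropy solutions was shown by Marconi \cite{MarReg}.

\begin{proof}
\emph{Step 1: a criterion in dimension one.} Assume that $d=1$ and that $a'$ is H\"older continuous. Suppose that there are intervals $I_j=[v_j,v_j']\subset[0,1]$, of length $\delta_j$ comparable to $2^{-j}$ and within distance $O(2^{-j})$ of a point $v_*$, such that
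\begin{equation}\label{Flat}
|a-\hbox{(chord of $a$ over $I_j$)}|\le C\delta_j^{p-1}\quad\hbox{ on }I_j\,.
\end{equation}
By a Galilean change of variables, we may assume that $a'(v_*)=0$. On the convex hull of $I_j\cup I_{j+1}$, the speed $a'$ is then $o(j^{-2})$.

Let $j_0$ be large, and let $X_j:=[1/(j+1),1/j]$ for $j\ge j_0$. Define initial data equal to $v_j$ on $X_j$, except in the middle third of $X_j$. There the data alternate between $v_j$ and $v_j'$ on consecutive intervals of length $h_j=o(j^{-2})$. Take the value $v_*$ for $x<0$ and $v_{j_0}$ for $x>1/j_0$.

First let $h_j:=\delta_j^p$, and move each jump at its Rankine--Hugoniot speed. The jumps inside $X_j$ are parallel, and all jumps in $X_j$ have speed $o(j^{-2})$. Hence none collide before $t=1$, and we obtain a weak solution. A jump between $v$ and $v'$ contributes $\int_v^{v'}|a-\hbox{chord}|$ to $|m|$ per unit time. By \eqref{Flat}, the total mass of $m$ is at most
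$$
C\sum_j\big(j^{-2}h_j^{-1}\delta_j^p+2^{-2j}\big)<\infty\,.
$$
On the other hand, on a fixed compact subset of $\Omega$,
$$
\iint|u(t,x+h_j)-u(t,x)|^qdxdt\ge cj^{-2}h_j^{q/p}\,.
$$
This excludes $s>1/p$, while any single jump excludes $s>1/q$.

Next let $h_j:=j\delta_j^{p-2}$, and consider the entropy solution. For $t<1$, it is obtained by juxtaposing the solutions issued from the middle thirds and the solutions of the Riemann problems at the points $1/j$. Indeed these waves have speed $o(j^{-2})$, so they do not meet. In the $j$-th group of oscillations, $u$ takes its values in $I_j$. Transport one of the intervals of length $h_j$ with speed equal to the slope of the chord over $I_j$. By \eqref{CL} and \eqref{Flat}, the integral of $u(t,\cdot)$ over this interval changes by $O(\delta_j^{p-1})=o(h_j\delta_j)$. Thus, for large $j$ and on a fixed bounded interval,
$$
\int|u(t,x+h_j)-u(t,x)|\,dx\ge cj^{-2}\delta_j\,.
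$$
This excludes $W^{s,1}_{loc}$ for $s>1/(p-2)$.

\smallskip
\emph{Step 2: case} (a). Choose $v_*$, $\tau$ and $\xi\ne0$ such that $\tau+\xi\cdot a'(v)=O(|v-v_*|^\beta)$. The scalar flux $\xi\cdot a$ satisfies \eqref{Flat} with $p=\beta+2$ on intervals of length $2^{-j}$ having $v_*$ as an endpoint. If $u$ is the quasi-solution given by Step 1 for this flux, then $u(t,\xi\cdot x)$ has the required properties.

\smallskip
\emph{Step 3: case} (b). Let $\Theta:[0,1]\to[0,1]$ be smooth on $(0,1)$ with positive derivative, equal to $y^\beta$ near $0$ and to $1-(1-y)^\beta$ near $1$. For $j\ge1$, cut the block $[2^{-j},2^{1-j}]$ into an odd number, at least $3$, of equal intervals whose length $\lambda_j$ is comparable to $2^{-j\beta/r}$. On these intervals, let $a'$ alternately rise from $2^{-j\beta}$ to $2^{(1-j)\beta}$ along an affine copy of $\Theta$, and fall back along its mirror image. Set $a'(0)=0$. Then $a'$ is continuous.

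On each small interval, the H\"older seminorm of exponent $r-k$ of the $k$-th derivative of $a'$ is at most $C2^{-j\beta}\lambda_j^{-r}\le C$. If $k\ge1$, the derivatives of $a'$ of orders $1,\dots,k$ vanish at the endpoints of these intervals and tend to $0$ as $v\to0$, so that $a'\in C^r$. If $k=0$, the same conclusion holds because the oscillation of $a'$ on $[0,2^{1-j}]$ is $O(\lambda_j^r)$.

To check \eqref{ND}, it suffices to bound the measure of $\{a'\in Y\}$ for an interval $Y$ of length $\eps$. The ranges of $a'$ on different blocks have disjoint interiors. The blocks whose range is contained in $Y$ satisfy $2^{-j\beta}\le\eps$, so their total length is $O(\eps^{1/\beta})$. At most two other blocks contribute. Since $|\Theta(y)-\Theta(y')|\ge c|y-y'|^\beta$, each of them contributes at most $C2^{-j}(2^{j\beta}\eps)^{1/\beta}=C\eps^{1/\beta}$.

Finally, let $I_j$ be the $j$-th block with its last small interval removed. On $I_j$, the function $a'$ runs through a whole number of periods of length $2\lambda_j$. Hence $a$ differs from its chord by $O(2^{-j\beta}\lambda_j)$, which is \eqref{Flat}.
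\end{proof}

\section{One Convex Entropy Controls the Others}\label{S-One}

Throughout this section $d=1$ and $a\in C^1([0,1])$ is strictly convex. We first derive the following corollary, which contains the last assertion of Theorem \ref{T-One}, from the inequalities stated in that theorem.

\begin{Cor}\label{C-One}
Assume that $\mu_\eta$ is a signed Radon measure for one $\eta\in C^2([0,1])$ with $\eta''>0$. Then $u$ is a quasi-solution, and
$$
\int\eta''(v)\,|m|(\cdot,dv)=|\mu_\eta|\,.
$$
If moreover $a\in C^2$ and $a'(v)-a'(w)\ge c(v-w)^\beta$ for $v>w$, then $u\in B^{1/p,p}_{\infty,loc}(\Omega)$ with $p=\beta+2$.
\end{Cor}

\begin{proof}
Let $\omega\in C([0,1])$ with $|\omega|\le\eta''$. Applying the inequalities of Theorem \ref{T-One} with $\theta''=\omega^+$ and $\theta''=\omega^-$ gives $|\int\omega\,m\,dv|\le|\mu_\eta|$. Denote by a subscript $\eps$ the mollification in $(t,x)$, so that $m_\eps$ is a continuous function. Taking the supremum over $\omega$ at each point gives $\int\eta''|m_\eps|\,dv\le|\mu_\eta|_\eps$. Hence $m$ is a measure and $\int\eta''|m|\le|\mu_\eta|$. The reverse inequality follows from \eqref{Kin}.

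The last statement is then \cite[Theorem 4.1]{GP}, which asserts this regularity for quasi-solutions under the stated assumption on $a$. When $a''>0$, it is also the case $r=\beta=1$ of Theorem \ref{T-Main}.
\end{proof}

Under the same assumptions, \cite[Theorem 5.1]{GP} gives $p=\beta+3$. Another consequence is that Marconi's theorem \cite{MarBur}, on the rectifiability of the entropy defect measure for the Burgers equation, needs only one entropy.

Both the dimension and the convexity of $a$ matter here. If $d\ge2$, then for any two states and any $\eta$ there is a nonzero $\zeta\in\bR^{d+1}$ orthogonal to the jumps of $(u,a(u))$ and of $(\eta(u),q_\eta(u))$. Every measurable function of $\zeta\cdot z$ taking these two values is a weak solution with $\mu_\eta=0$. The same happens for $d=1$ with $a(v)=v^3$, $\eta(v)=v^2$ and the states $\pm1$.

\smallskip
The proof of Theorem \ref{T-One} uses the Hopf--Lax formula. Extend $a$ to a strictly convex, superlinear $C^1$ function on $\bR$, with Legendre transform $L$, and set
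$$
S^+_\tau g(x):=\min_y\Big(g(y)+\tau L\Big(\frac{x-y}\tau\Big)\Big)\,,\qquad
S^-_\tau g(y):=\max_x\Big(g(x)-\tau L\Big(\frac{x-y}\tau\Big)\Big)\,.
$$
These operators preserve order, and $S^-_\tau S^+_\tau g\le g$. We recall the following classical facts (see \cite{Daf}), for a Lipschitz function $g$ with $0\le g'\le1$.

\begin{itemize}
\item The extrema are attained with $|x-y|\le\tau\max_{[0,1]}|a'|$.
\item The function $(s,x)\mapsto S^+_sg(x)$ is a Lipschitz a.e.\ solution of
\begin{equation}\label{HJ}
\pa_s\psi+a(\pa_x\psi)=0\,,\qquad0\le\pa_x\psi\le1\,.
\end{equation}
Its $x$-derivative is the entropy solution with data $g'$, and is continuous in $s\ge0$ with values in $L^1_{loc}$.
\item By reflection, the same is true of $(s,x)\mapsto S^-_{-s}g(x)$ for $s\le0$, except that the productions of convex entropies are now nonnegative.
\end{itemize}

Every Lipschitz a.e.\ solution $\psi$ of \eqref{HJ} satisfies $\psi(t)\le S^+_\tau\psi(t-\tau)$. This follows by integrating the inequality $\pa_s\psi+w\pa_x\psi\le L(w)$ along lines.

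We shall compare $\psi(t)$ with $S_\tau^+\psi(t-\tau)$ through the taut string stretched between these two functions. The taut string is a classical device (see e.g.\ \cite{DK}). What we need is that it minimizes all convex functionals of the slope at once.

\begin{Lem}\label{L-String}
Let $g_-\le g_+$ be Lipschitz functions on $\bR$ with slopes in $[0,1]$, and let $X$ be a bounded open interval. There is a function $g$ with slopes in $[0,1]$ and $g_-\le g\le g_+$ such that
$$
\int\phi\,\theta(g')\,dx\le\int\phi\,\theta(g_\pm')\,dx+\|\theta'\|_{L^\infty}\int|\phi'|(g_+-g_-)\,dx
$$
for both signs, all convex $\theta\in C^1([0,1])$ and all nonnegative $\phi\in C^1_c(X)$.
\end{Lem}

We postpone the proof of this lemma to the end of the section.

\begin{proof}[Proof of Theorem \ref{T-One}]
It suffices to prove that $\mu_\theta\le\mu_\eta^+$. This makes $\mu_\theta$ a measure, and the same bound for $\eta-\theta$ gives $\mu_\theta\ge-\mu_\eta^-$.

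By \eqref{CL}, there is a Lipschitz solution $\psi$ of \eqref{HJ} on $\Omega$ with $\pa_x\psi=u$. We use this identity to define $u(t,\cdot)$ for every $t$. Fix a nonnegative $\phi\in C^\infty_c(\Omega)$, and a bounded open interval $X$ such that $\phi$ is supported in $(0,T_*)\times X$. Almost every time $t$ has the following two properties:
\begin{itemize}
\item $t$ is a Lebesgue point of $s\mapsto u(s,\cdot)\in L^1_{loc}(\bR)$;
\item for a.e.\ $x$, the function $\psi$ is differentiable at $(t,x)$ and satisfies \eqref{HJ} there.
\end{itemize}
Fix such a $t$. In Steps 1--3, we write $\phi$ for $\phi(t,\cdot)$. The symbol $o(\tau)$, for integrated quantities, refers to the limit $\tau\to0$ at fixed $t$; all these quantities are also bounded by $C\tau$, uniformly in $t$.

\smallskip
\emph{Step 1: two comparison solutions.} For $t-\tau\le s\le t$, let $\bar\psi(s):=S^+_{s-t+\tau}\psi(t-\tau)$. Let $g$ be given by Lemma \ref{L-String} with $g_-=\psi(t)$ and $g_+=\bar\psi(t)$, and let $\zeta(s):=S^-_{t-s}g$. Then
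\begin{equation}\label{Order}
\zeta(t)=g\ge\psi(t)\,,\qquad\zeta(t-\tau)\le S^-_\tau S^+_\tau\psi(t-\tau)\le\psi(t-\tau)\,.
\end{equation}
We claim that, for each $\Psi\in\{\psi,\bar\psi,\zeta\}$,
\begin{equation}\label{Close}
\int_X(\bar\psi-\psi)(t,x)\,dx=o(\tau)\,,\qquad\int_{t-\tau}^t\int_X|\pa_x\Psi(s,x)-u(t,x)|\,dxds=o(\tau)\,.
\end{equation}

Indeed, let $x$ be a Lebesgue point of $u(t,\cdot)$ such that $\psi$ is differentiable at $(t,x)$ with gradient $(-a(v),v)$, where $v=u(t,x)$. The tangent plane $\pi$ of $\psi$ at this point is an affine solution of \eqref{HJ}, and is propagated exactly by $S^\pm$. By finite speed of propagation, $\psi$, $\bar\psi$, $g$ and $\zeta$ are, in this order, all equal to $\pi+o(\tau)$ within any distance $O(\tau)$ of $(t,x)$. As $0\le\bar\psi-\psi\le C\tau$, dominated convergence gives the first estimate.

Next, let $Q:=(t-\tau,t)\times(x-\tau,x+\tau)$. Integrating the two derivatives of $\Psi-\pi$ over $Q$ and using \eqref{HJ}, we get
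$$
\fint_Q\big(a(\pa_x\Psi)-a(v)-a'(v)(\pa_x\Psi-v)\big)\to0\,.
$$
By strict convexity, $\fint_Q|\pa_x\Psi-v|\to0$. Hence $\fint_Q|\pa_x\Psi(s,y)-u(t,y)|\,dyds\to0$. Integrating in $x$ gives the second estimate in \eqref{Close}.

\smallskip
\emph{Step 2: the entropy $\eta$.} In the strip $t-\tau<s<t$, set
$$
\tilde u:=\pa_x\zeta\,,\qquad w:=\zeta-\psi\,,\qquad H:=\eta(u)-\eta(\tilde u)\,,\qquad K:=q_\eta(u)-q_\eta(\tilde u)\,.
$$
Since the entropy production of $\tilde u$ is nonnegative, $\pa_sH+\pa_xK\le\mu_\eta^+$. Moreover,
$$
\begin{aligned}
-(H\pa_sw+K\pa_xw)&=(u-\tilde u)K-(a(u)-a(\tilde u))H\\
&=\frac12\int_{\tilde u}^u\!\int_{\tilde u}^u(a'(v)-a'(v'))(\eta'(v)-\eta'(v'))\,dvdv'\ge0\,.
\end{aligned}
$$
This is Tartar's inequality \cite{Tartar}. As in \cite{DOW04}, we exploit it by testing against a function of the potential.

Let $F:\bR\to[0,1]$ be smooth and nondecreasing, and vanish on a neighborhood of $(-\infty,0]$. By \eqref{Order}, $F(w)$ vanishes near $s=t-\tau$. Test the inequality for $(H,K)$ with the Lipschitz function $\phi F(w)$, multiplied by a cutoff in time that increases to $\indc_{s<t}$. The term containing $F'(w)$ has a favorable sign, and we are left with
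$$
\int\phi F(w)H\big|_{s=t}\,dx\le\int_{(t-\tau,t)\times\bR}\phi\,d\mu_\eta^++\int_{t-\tau}^t\int|\phi'||K|\,dxds\,.
$$
The last term is $o(\tau)$ by \eqref{Close}. Let $F$ increase to $\indc_{(0,\infty)}$. At time $t$ one has $w\ge0$, and $H=0$ a.e.\ on $\{w=0\}$. Therefore
\begin{equation}\label{Eta}
\int\phi\,\big(\eta(u(t))-\eta(g')\big)\,dx\le\int_{(t-\tau,t)\times\bR}\phi\,d\mu_\eta^++o(\tau)\,.
\end{equation}

\smallskip
\emph{Step 3: the entropy $\theta$.} Apply Lemma \ref{L-String} to the convex function $\eta-\theta$ and the lower obstacle. By \eqref{Close},
\begin{equation}\label{Th1}
\int\phi\,\big(\theta(u(t))-\theta(g')\big)\,dx\le\int\phi\,\big(\eta(u(t))-\eta(g')\big)\,dx+o(\tau)\,.
\end{equation}
Applying it to $\theta$ and the upper obstacle gives
\begin{equation}\label{Th2}
\int\phi\,\big(\theta(g')-\theta(\pa_x\bar\psi(t))\big)\,dx\le o(\tau)\,.
\end{equation}
Finally, $\pa_x\bar\psi$ is the entropy solution issued from $u(t-\tau)$. Its entropy inequality and \eqref{Close} give
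\begin{equation}\label{Th3}
\int\phi\,\big(\theta(\pa_x\bar\psi(t))-\theta(u(t-\tau))\big)\,dx\le\tau\int\phi'\,q_\theta(u(t))\,dx+o(\tau)\,.
\end{equation}

\smallskip
\emph{Step 4: conclusion.} Adding \eqref{Eta}--\eqref{Th3} and dividing by $\tau$, we obtain, for a.e.\ $t$,
$$
\begin{aligned}
\int\phi(t,x)\frac{\theta(u(t,x))-\theta(u(t-\tau,x))}\tau\,dx-\int\pa_x\phi(t,x)\,q_\theta(u(t,x))\,dx&\\
\le\frac1\tau\int_{(t-\tau,t)\times\bR}\phi(t,x)\,d\mu_\eta^+(s,x)+e_\tau(t)&\,.
\end{aligned}
$$
Here $e_\tau$ may be taken to be the least nonnegative function for which the inequality holds. It is then measurable and uniformly bounded, and it tends to $0$ a.e. Integrating in $t$ and letting $\tau\to0$ gives
$$
-\iint\big(\theta(u)\pa_t\phi+q_\theta(u)\pa_x\phi\big)\,dxdt\le\int\phi\,d\mu_\eta^+\,,
$$
which is the desired bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L-String}]
Let $g$ minimize $\int_X(g')^2dx$ among all functions with slopes in $[0,1]$ that lie between $g_-$ and $g_+$. A minimizer exists by compactness and lower semicontinuity.

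On a short interval in $X\cap\{g>g_-\}$, replacing $g$ by the minimum of $g$ and its chord is admissible. This strictly lowers the integral unless $g$ already lies below its chord. Hence $g$ is convex on each component of $X\cap\{g>g_-\}$. Likewise, $g$ is concave on each component of $X\cap\{g<g_+\}$.

Fix a sign, and let $\Delta:=g_\pm-g$. By convexity of $\theta$,
$$
\phi\,\big(\theta(g'_\pm)-\theta(g')\big)\ge\theta'(g')(\phi\Delta)'-\theta'(g')\phi'\Delta\,.
$$
One has $(\phi\Delta)'=0$ a.e.\ on $\{\Delta=0\}$. On each component of $X\cap\{\Delta\ne0\}$, the function $\theta'(g')$ is monotone, and
$$
\int\theta'(g')(\phi\Delta)'\,dx=-\int\phi\,\Delta\,d\big(\theta'(g')\big)\ge0\,,
$$
because $g$ is convex where $\Delta<0$ and concave where $\Delta>0$. Since $|\Delta|\le g_+-g_-$, the lemma follows.
\end{proof}

\end{document}
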